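\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cO}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bc}{\mathbf c}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{L\otimes L}
\DeclareMathOperator{\tr}{tr}

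\begin{document}

\title[Gravitational wave tails for the Einstein--Vlasov system]{Modified scattering and the tail of the gravitational memory for the Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the late-time behavior of the gravitational radiation emitted by small data solutions to the massive Einstein--Vlasov system, without symmetry assumptions. First, we prove that the metric has a self-similar profile at timelike infinity, and that the distribution function converges along logarithmically corrected straight lines. We then show that the radiation field tends to an explicit limit, the memory, and that it approaches this limit like the inverse of the retarded time. We compute the coefficient of this tail from the scattering state. This establishes, for a nonlinear Cauchy problem, the classical logarithmic soft graviton theorem predicted by Laddha, Sahoo and Sen. Finally, we exhibit arbitrarily small data for which the tail does not vanish.
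\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we are interested in the gravitational waves produced by a cloud of massive particles which disperses to infinity. The cloud is described by a distribution function $f\geq 0$ on the unit mass shell of a spacetime $([0,\infty)\times\R^3,g)$. The pair $(g,f)$ solves the \emph{Einstein--Vlasov system}
\begin{equation}\label{EV}
\begin{cases}
\mathrm{Ric}(g)-\frac12R(g)\,g=8\pi T,\\
T^{\mu\nu}=\int f\,p^\mu p^\nu\dd\mathrm{vol}(p),\\
\mathbf X_g f=0,
\end{cases}
\end{equation}
where $\mathbf X_g$ generates the geodesic flow, and the integral runs over the future unit timelike vectors at a point.

The stability of Minkowski space in vacuum was proved by Christodoulou and Klainerman \cite{CK93}, and later in wave coordinates by Lindblad and Rodnianski \cite{LR10}. Lindblad \cite{Li17} obtained the radiation field, the interior asymptotics and the mass loss law in these coordinates, and Hintz and Vasy \cite{HV20} obtained full asymptotic expansions. For the system \eqref{EV}, small data global existence is due to Rein and Rendall \cite{RR92} in spherical symmetry. The general case was settled independently by Lindblad--Taylor \cite{LT20} and Fajman--Joudioux--Smulevici \cite{FJS21}; see also Wang \cite{Wa22}. For a massive scalar field in place of Vlasov matter, the asymptotics have been studied by Ionescu and Pausader \cite{IP22}, by Chen and Lindblad \cite{CL23} on a model system, and by Ma, Wu and Zhang \cite{MWZ26} at null infinity.

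For kinetic equations on a flat background, it is known that long-range forces lead to \emph{modified scattering}. This was shown for the Vlasov--Poisson system by Choi and Kwon \cite{CK16} and by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}, and higher order expansions were found in \cite{BV24,ST25}. Bigorgne \cite{Bi25,Bi23} treated the Vlasov--Maxwell system. Our starting point is the argument of Bigorgne, Velozo Ruiz and Velozo Ruiz \cite{BVV23}, which builds on \cite{Bi25}, for the Vlasov--Poisson system with a trapping potential. These authors first accept a small loss in their pointwise estimates. The term which causes the loss is a derivative along the stable leaves, so it disappears when one averages over these leaves. The averages therefore converge, and their limit determines the force field at infinity.

In general relativity, there are precise predictions for the signal that dispersing matter leaves at null infinity. The radiation field should not return to its initial value. This is the \emph{memory effect}, which receives a contribution from the escaping masses \cite{BT87} and another from the radiation itself \cite{Ch91,Th92}. Laddha and Sen \cite{LS18} predicted that the memory is attained only at the rate $1/u$, where $u$ is the retarded time. Sahoo and Sen \cite{SS19,SS22} gave a universal formula for the coefficient, now known as the \emph{classical logarithmic soft graviton theorem}. It has been derived by iteration of the field equations in \cite{SSS20}, and recently in position space by Boschetti and Campiglia \cite{BC26}, within the framework of \cite{CGW23}, and by Comp\`ere, Fontaine, Liu and Nguyen \cite{CFLN26}. These derivations are perturbative, or take the form of the asymptotic expansions as an assumption. The mathematical theory of nonlinear tails, for which we refer to Luk--Oh \cite{LO24} and Luk--Oh--Yu \cite{LOY25}, concerns wave equations without massive sources. To our knowledge, the formula of Sahoo and Sen has not been proved for solutions of the Cauchy problem for the Einstein equations with massive matter.

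We prove it here for the solutions of \cite{LT20}, under an assumption on the expansion of the data at spatial infinity. Along the way, we obtain modified scattering for \eqref{EV}, the balance of energy and momentum, and the formula for the memory.

\subsection{A first look at the main results}

We use wave coordinates $(t,x)$, and write $r=|x|$, $\omega=x/r$ and $L=(1,\omega)$. The mass shell is parametrized by the covariant momenta $v_i=g_{i\mu}p^\mu$. We set
$$\la v\ra=\sqrt{1+|v|^2},\qquad \hat v=\frac{v}{\la v\ra},\qquad \bv=(\la v\ra,v),\qquad \cosh d(v,v')=\la v\ra\la v'\ra-v\cdot v'.$$
Thus $d$ is the distance on the unit hyperboloid $\mathbb H^3$. In this subsection, $(g,f)$ is a small data solution of \cite{LT20} with ADM mass $M$, whose data have the expansion (D3) of Section \ref{sec:main}.

\begin{theorem}[Modified scattering]\label{thm:intro1}
The spatial averages $\int f(t,x,v)\dd x$ converge to a function $Q_\infty(v)$. Define
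\begin{equation}\label{phi}
\phi_\infty(v):=-\int_{\R^3}\frac{e^{-2d(v,v')}}{\sinh d(v,v')}\,Q_\infty(v')\dd v'.
\end{equation}
Then there is a regular, compactly supported function $f_\infty$ such that
$$f\big(t,\,x+(t-2M\log t)\hat v+\log t\,\nabla\phi_\infty(v),\,v\big)\longrightarrow f_\infty(x,v)\qquad\text{as }t\to\infty.$$
\end{theorem}

\begin{remark}
The kernel in \eqref{phi} is a multiple of the Green function of $3-\Delta_{\mathbb H^3}$. Hence the role of the asymptotic Poisson equation of \cite{BVV23} is played by
$$(\Delta_{\mathbb H^3}-3)\phi_\infty=4\pi\la v\ra Q_\infty .$$
This operator is familiar from the formal description of timelike infinity \cite{CGW23}. The emitted radiation also deflects the particles at order $\log t$. It is absent from the formula because the conservation laws allow us to eliminate it in favor of $M$.
\end{remark}

Let $\Pi$ be the projection onto the plane $\omega^\perp\subset\R^3$. The transverse traceless part of a symmetric tensor $D$ is $D^\TT:=\Pi D\Pi-\frac12\tr(\Pi D)\Pi$. We denote by $\odot$ the symmetrized tensor product, so that $v\odot v=v\otimes v$. The \emph{radiation field} and the \emph{radiated energy per solid angle} are
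\begin{equation}\label{Sigma}
\Sigma(s,\omega):=\lim_{r\to\infty}r\,g^\TT(s+r+2M\log r,r\omega),\qquad \mathcal E(\omega):=\frac1{32\pi}\int_\R|\partial_s\Sigma|^2\dd s.
\end{equation}

\begin{theorem}[The memory and its tail]\label{thm:intro2}
The radiation field exists, and
$$\Sigma(s,\omega)=\frac{B_0(\omega)}{s}+o\Big(\frac1{|s|}\Big)\ \text{ as }s\to-\infty,\qquad \Sigma(s,\omega)=A(\omega)+\frac{B_0(\omega)+B(\omega)}{s}+o\Big(\frac1s\Big)\ \text{ as }s\to+\infty,$$
where $B_0$ is read off from the data at spatial infinity, and
\begin{align}
A(\omega)&:=4\int_{\R^3}\frac{(v\otimes v)^\TT}{\la v\ra-\omega\cdot v}\,Q_\infty(v)\dd v+4\int_{\Sp}\frac{(\omega'\otimes\omega')^\TT}{1-\omega\cdot\omega'}\,\mathcal E(\omega')\dd\omega',\label{A}\\
B(\omega)&:=4\int_{\R^3}\Big(v\odot\nabla\phi_\infty+\frac{\omega\cdot\nabla\phi_\infty}{\la v\ra-\omega\cdot v}\,v\otimes v\Big)^\TT Q_\infty(v)\dd v.\label{B}
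\end{align}
There are arbitrarily small data with $B_0\equiv0$ and $B\not\equiv0$.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\alph*)]
\item Inserting \eqref{phi} in \eqref{B}, and writing $\gamma=\cosh d(v,v')$, we find
$$B=8\iint\Big(\frac{\gamma(\gamma^2-\frac32)}{(\gamma^2-1)^{3/2}}-1\Big)\Big(v\odot v'-\frac{\la v'\ra-\omega\cdot v'}{\la v\ra-\omega\cdot v}\,v\otimes v\Big)^\TT Q_\infty(v)Q_\infty(v')\dd v\dd v'.$$
This is \cite[formula (1.11)]{SS22} for one incoming body and a continuum of outgoing ones. Note that the waveform in that paper is one half of the metric perturbation.
\item Smallness serves only to provide the rough bounds of Definition \ref{def:disp}. The theorems hold for any solution which satisfies them. We do not treat non-compactly supported matter, nor particles coming in from past timelike infinity.
\item We use the averaging argument of \cite{BVV23} twice. For the matter, we average in $x$ at fixed $v$. For the gravitational energy, we average across the light cone at fixed $(r,\omega)$. Let $h$ be the metric perturbation and $S$ the scaling vector field. The two averages show that $(S+1)h$ decays faster than $h$, so $h$ is asymptotically homogeneous. To reach the next order, we study
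$$w=(S+1)(S+2M\partial_t+2)h.$$
With the correction $2M\partial_t$, all the gravitational self-interactions in the equation for $w$ collapse, at large scales, to a point source at the origin. The gauge condition fixes its strength. The tail then appears as the coefficient of a Dirac mass on the light cone in the scaling limit of $w$.
\end{enumerate}
\end{remark}

\subsection{Outline of the paper}
\begin{itemize}
\item \textbf{Section \ref{sec:prelim}.} We write the equations in wave coordinates, introduce decay classes, and collect facts on the linear wave equation.
\item \textbf{Section \ref{sec:main}.} We give the hypotheses and the precise theorems.
\item \textbf{Section \ref{sec:profile}.} We construct the self-similar profiles and the radiation field.
\item \textbf{Section \ref{sec:scatt}.} We prove modified scattering, and expand $T$ to second order.
\item \textbf{Section \ref{sec:tail}.} We compute the memory and its tail.
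\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We write $X=(t,x)$, $\la X\ra=(1+t^2+r^2)^{1/2}$, $u=t-r$, $e_0=(1,0,0,0)$ and $\dot\phi=\partial_t\phi$. Indices are moved with $\eta=\mathrm{diag}(-1,1,1,1)$, which also defines traces, products of four-vectors, and $\Box=-\partial_t^2+\Delta$. We identify $L$ with the vector field $\partial_t+\partial_r$.

\subsection{The equations in wave coordinates}

Set $h^{\mu\nu}:=\eta^{\mu\nu}-\sqrt{|g|}\,g^{\mu\nu}$, where $|g|=|\det g|$. Then $g=\eta+h-\frac12(\tr h)\eta+O(h^2)$. In wave coordinates, the Einstein equations take the classical form (see \cite[\S96]{LL} or \cite[Section 2]{Bl14})
\begin{equation}\label{red}
\partial_\mu h^{\mu\nu}=0,\qquad -\Box h^{\alpha\beta}=\tau^{\alpha\beta}:=16\pi|g|T^{\alpha\beta}+\theta^{\alpha\beta}+\partial_\mu\partial_\nu\big(h^{\alpha\nu}h^{\beta\mu}-h^{\mu\nu}h^{\alpha\beta}\big).
\end{equation}
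Here $\theta$ is $16\pi|g|$ times the Landau--Lifshitz pseudotensor,
\begin{align}
\theta^{\alpha\beta}={}&\tfrac12g^{\alpha\beta}g_{\mu\nu}\partial_\rho h^{\mu\sigma}\partial_\sigma h^{\nu\rho}-2g_{\nu\sigma}g^{\mu(\alpha}\partial_\rho h^{\beta)\sigma}\partial_\mu h^{\nu\rho}+g_{\mu\nu}g^{\rho\sigma}\partial_\rho h^{\alpha\mu}\partial_\sigma h^{\beta\nu}\nonumber\\
&+\tfrac18\big(2g^{\alpha\mu}g^{\beta\nu}-g^{\alpha\beta}g^{\mu\nu}\big)P_g(\partial_\mu h,\partial_\nu h),\label{theta}
\end{align}
and $P_g(D,D'):=(2g_{\mu\rho}g_{\nu\sigma}-g_{\mu\nu}g_{\rho\sigma})D^{\mu\nu}D'^{\rho\sigma}$. The last term of \eqref{red} equals $\partial_\mu h^{\alpha\nu}\partial_\nu h^{\beta\mu}-h^{\mu\nu}\partial_\mu\partial_\nu h^{\alpha\beta}$, and its divergence vanishes identically. Therefore
\begin{equation}\label{cons}
\partial_\alpha\theta^{\alpha\beta}=0\qquad\text{outside the support of }T.
\end{equation}

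In the variables $(x,v)$, the function $f$ is constant along the flow of the Hamiltonian $-g_{0\mu}p^\mu$. Solving the mass shell relation, we write this Hamiltonian as $\la v\ra+\Phi(h(t,x),v)$, where $\Phi$ is smooth and
\begin{equation}\label{Phi}
\Phi(h,v)=-\frac1{2\la v\ra}\Big(h^{\mu\nu}\bv_\mu\bv_\nu+\frac12\tr h\Big)+O(h^2).
\end{equation}
Since $\mathrm{dvol}(p)=\mathrm dv/(\sqrt{|g|}\,p^0)$, we also have, for a smooth function $\Gamma$,
\begin{equation}\label{Gamma}
|g|T=\int_{\R^3}f\,\Gamma(h,v)\dd v,\qquad \Gamma(0,v)=\frac{\bv\otimes\bv}{\la v\ra}.
\end{equation}

\subsection{Vector fields and decay classes}

The letter $Z$ stands for any of the vector fields $\partial_\mu$, $\Omega_{ij}=x^i\partial_j-x^j\partial_i$, $t\partial_i+x^i\partial_t$ and $S=t\partial_t+r\partial_r$. Fix a large integer $N$ and a small $\delta>0$.

\begin{definition}
We write $\phi\in\cO(a,b)$ in a region if there
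$$|Z^I\phi|\lesssim\la X\ra^{-a+C\delta}\la u\ra^{-b}\qquad\text{for all }|I|\leq N-n.$$
\end{definition}

Throughout the paper, $n$ is an absolute integer and $C$ depends only on $N$. Both may increase from one line to the next, which happens finitely many times. We take $N$ large compared with the final value of $n$, and then $\delta$ so small that $C\delta\leq10^{-3}$ for the final value of $C$. Logarithms are absorbed in $\la X\ra^{C\delta}$. Implicit constants may depend on $N$, $\delta$ and the solution.

The exponents add under multiplication, and $\cO(a+1,b)\subset\cO(a,b+1)$. The standard inequality $\la u\ra|\partial\phi|\lesssim\sum|Z\phi|$ gives $\partial\,\cO(a,b)\subset\cO(a,b+1)$.

Given a small $\kappa>0$ and a large $R$, we define the \emph{wave zones}
$$\W:=\{|u|\leq2\kappa r,\ r\geq R\},\qquad \W':=\{|u|\leq\kappa r,\ r\geq2R\}.$$
We fix a cutoff $\zeta=\zeta_1(u/r)\zeta_2(r)$, supported in $\W$ and equal to $1$ on $\W'$. Note that $S\zeta$ has compact support. Outside $\W'$ we have $\cO(a,b)=\cO(a+b,0)$.

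In $\W$, the fields $Z$ and the fields $\partial_t$, $u\partial_t$, $rL$, $\Omega_{ij}$ are linear combinations of one another, with coefficients smooth in $(u/r,1/r,\omega)$. Either family may thus be used to define $\cO(a,b)$. We have
$$S=rL+u\partial_t,\qquad \partial_\mu=-L_\mu\partial_t+\bar\partial_\mu,\qquad\text{where}\quad\bar\partial_0:=0,\quad\bar\partial_i:=\omega_iL+r^{-1}\omega^j\Omega_{ji}.$$
In particular, $\bar\partial\,\cO(a,b)\subset\cO(a+1,b)$ in $\W$.

\begin{lemma}\label{lem:int}
Let $b\in\{0,1\}$ and $\dot\phi\in\cO(a,b)$ in $\W$. Assume that $\phi\in\cO(a-1,1)$ and $\dot\phi\in\cO(a,1)$ in $\W\cap\{u\leq0\}$. Then $\phi\in\cO(a,b-1)$ in $\W$.
\end{lemma}

\begin{proof}
The fields $rL$ and $\Omega_{ij}$ commute with $\partial_t$ and $u\partial_t$. A string of fields which contains $\partial_t$ or $u\partial_t$ is controlled by the first hypothesis. For the other strings, integrate in $t$ from the boundary $u=-2\kappa r$.
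\end{proof}

\subsection{The linear wave equation}

We say that a function of $x$ is $O(r^{-a})$ \emph{with derivatives} if its derivatives of order $j\leq N-n$ are $O(\la r\ra^{-a-j})$. Let $\cN$ be the class of functions of the form
$$\partial_\mu\Xi^\mu+\Xi,\qquad\Xi^\mu\in\cO(2,1),\quad\Xi\in\cO(3,1).$$
The next lemma is a variant of classical estimates \cite{Jo79,As86}. A similar gain for differentiated sources is used in \cite{MTT12}.

\begin{lemma}\label{lem:wave}
Let $b\in\{0,1\}$. Assume that $\phi(0)=O(r^{-1-b+C\delta})$ and $\dot\phi(0)=O(r^{-2-b+C\delta})$, with derivatives.
\begin{enumerate}[label=(\alph*)]
\item If $\Box\phi\in\cO(2+b,1)$, then $\phi\in\cO(1,b)$.
\item If $b=1$ and $\Box\phi\in\cN$, then $\phi\in\cO(1,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In part (a), the functions $Z^I\phi$ satisfy the same hypotheses as $\phi$, since the equation controls the higher time derivatives at $t=0$. So it suffices to bound $|\phi|$. The fundamental solution is positive. By comparison with the radial solution, a source bounded by $\la X\ra^{-a'}\la u\ra^{-b'}$ contributes at most a multiple of
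\begin{equation}\label{john}
\frac1r\int_{|u|}^{t+r}\la\alpha\ra^{1-a'}\int_{-\alpha}^u\la\beta\ra^{-b'}\dd\beta\dd\alpha .
\end{equation}
In our case, this is bounded by
$$\frac1r\int_{|u|}^{t+r}\la\alpha\ra^{-1-b+C\delta}\dd\alpha\lesssim\la X\ra^{-1+C\delta}\la u\ra^{-b}.$$
Kirchhoff's formula bounds the contribution of the data by the same integral when $2t\geq\la r\ra$, and by $\la r\ra^{-1-b+C\delta}$ otherwise.

For (b), solve $\Box\psi^\mu=\Xi^\mu$ with zero data. By (a), $\psi^\mu\in\cO(1,0)$, so $\partial_\mu\psi^\mu\in\cO(1,1)$. The data of $\partial_\mu\psi^\mu$ are $(0,-\Xi^0)$. Hence (a) applies to $\phi-\partial_\mu\psi^\mu$ with $b=1$.
\end{proof}

We will identify limits by duality. For $\xi\in C_c^\infty(\{t>0\})$, the advanced solution
$$\varphi(t,x):=\int_{\R^3}\frac{\xi(t+|y|,x+y)}{4\pi|y|}\dd y$$
of $-\Box\varphi=\xi$ is smooth and has bounded support in $\{t\geq0\}$. For every smooth $\phi$,
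\begin{equation}\label{green}
\int\phi\,\xi\dd X=\int_{t>0}(-\Box\phi)\,\varphi\dd X+\int_{t=0}(\dot\phi\,\varphi-\phi\,\dot\varphi)\dd x.
\end{equation}
For a future causal vector $p$, we set
$$\Lambda_p(\varphi):=\int_0^\infty\varphi(sp)\dd s,\qquad G_p(X):=\frac{\mathbf 1_{\{t>r\}}}{\sqrt{(X\cdot p)^2-(X\cdot X)(p\cdot p)}},\qquad G:=\frac{\boldsymbol\delta(u)}{r},$$
where $\boldsymbol\delta$ is the Dirac mass. Then $G/4\pi$ is the retarded fundamental solution of $-\Box$, and $G_p=G*\Lambda_p$ is the Li\'enard--Wiechert potential of a half-line. Consequently,
\begin{equation}\label{LW}
4\pi\varphi(0)=\la G,\xi\ra,\qquad4\pi\Lambda_p(\varphi)=\la G_p,\xi\ra,\qquad p^\mu\partial_\mu G_p=G.
\end{equation}

\section{The main results}\label{sec:main}

\subsection{The class of solutions}

\begin{definition}\label{def:disp}
A smooth solution of \eqref{EV} on $\{t\geq0\}$, in wave coordinates and with spacelike slices $\{t=\mathrm{const}\}$, is \emph{$(N,\delta)$-dispersive} if the following conditions hold.
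\begin{enumerate}[label=(D\arabic*)]
\item $|Z^Ih|\lesssim\la X\ra^{-1+\delta}$ for $|I|\leq N$.
\item There are $R_0>0$ and $c_0<1$ such that $|x|\leq R_0+c_0t$ and $|v|\leq R_0$ on the support of $f$.
\item There are smooth tensors $a_0$ and $a_1$ on $\R^3\setminus\{0\}$, homogeneous of degrees $-2$ and $-3$, such that, for $r\geq1$ and with derivatives,
$$h(0,x)=\frac{4M}r\,e_0\otimes e_0+a_0(x)+O(r^{-3}),\qquad\dot h(0,x)=a_1(x)+O(r^{-4}).$$
\end{enumerate}
\end{definition}

Condition (D3) concerns the data only. The other two are supplied by the following result, which is the only nonlinear estimate that we take from the literature. Let $\chi_0$ be a smooth cutoff which vanishes on $[0,1/2]$ and equals $1$ on $[3/4,\infty)$.

\begin{theorem}[Lindblad--Taylor {\cite[Theorem 1.2 and Section 1.3]{LT20}}]\label{thm:LT}
Let $0<\gamma<1$ and $N'\geq11$. Consider data $(g,\partial_tg,f_0)$ which satisfy the constraints and the wave coordinate condition, with $f_0$ supported in a given compact set. Write $g=\eta+\chi_0(r/t)\chi_0(r)\frac{2M}r\mathrm{Id}+g^1$, with $M\geq0$. If
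$$\sum_{|I|\leq N'}\big\|\la r\ra^{\frac12+\gamma}\partial Z^Ig^1(0)\big\|_{L^2}+\|f_0\|_{H^{N'}}+M\leq\varepsilon$$
and $\varepsilon$ is small enough, then the solution is global, (D2) holds, and
$$|Z^Ig^1|\leq C_{N'}\,\varepsilon\,(1+t)^{C_{N'}\varepsilon}(1+t+r)^{-1}\qquad\text{for }|I|\leq N'-3.$$
\end{theorem}

Thus, for any $N$ and $\delta$, all sufficiently small smooth data which satisfy (D3) give rise to $(N,\delta)$-dispersive solutions.

\subsection{Precise statements}

In the next two theorems, $N$ is larger than an absolute constant, $\delta>0$ is small in terms of $N$, and $(g,f)$ is an $(N,\delta)$-dispersive solution.

\begin{theorem}\label{thm:scatt}
The following properties hold.
\begin{enumerate}[label=(\alph*)]
\item The averages $\int f(t,x,v)\dd x$ converge in $C^{N-n}$ to a compactly supported function $Q_\infty$.
\item The limit $\Sigma$ in \eqref{Sigma} exists and is of class $C^2$, and $\mathcal E$ is continuous.
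\item Let $\m$ be the measure on future causal vectors given by $\int F\dd\m=\int F(\bv)Q_\infty\dd v+\int F(1,\omega)\mathcal E\dd\omega$. Then
\begin{equation}\label{balance}
\int p\dd\m(p)=Me_0.
\end{equation}
Moreover, $h-h_\infty\in\cO(1,1)$ in $\{|u|\geq1\}$, where
\begin{equation}\label{hinf}
h_\infty=\frac{4M}r\mathbf 1_{\{r>t\}}\,e_0\otimes e_0+4\int p\otimes p\;G_p\dd\m(p).
\end{equation}
\item There is a compactly supported $f_\infty\in C^{N-n}(\R^6)$, with $\int f_\infty\dd x=Q_\infty$, such that for $t\geq1$
$$\big\|f\big(t,x+(t-2M\log t)\hat v+\log t\,\nabla\phi_\infty(v),v\big)-f_\infty(x,v)\big\|_{C^{N-n}_{x,v}}\lesssim t^{-1+C\delta}.$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:tail}
Let $A$ and $B$ be given by \eqref{A} and \eqref{B}, and let
\begin{equation}\label{B0}
B_0(\omega):=-\frac1{4\pi}\Big(\int_{\{y\cdot\omega=1\}}(a_1-\omega\cdot\nabla a_0)(y)\dd S(y)\Big)^\TT.
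\end{equation}
Then, uniformly in $\omega$,
\begin{align*}
\Sigma(s,\omega)&=\frac{B_0(\omega)}s+O\big(|s|^{-31/30}\big)&&\text{as }s\to-\infty,\\
\Sigma(s,\omega)&=A(\omega)+\frac{B_0(\omega)+B(\omega)}s+O\big(s^{-31/30}\big)&&\text{as }s\to+\infty.
\end{align*}
Both expansions can be differentiated once in $s$.
\end{theorem}

\begin{remark}
The tensor $B_0$ vanishes if the spatial components of $a_0$ and $a_1$ are equivariant under rotations, as for data which are Schwarzschild outside a compact set. It also vanishes if these components are pure trace. We have not tried to optimize the exponent $31/30$.
\end{remark}

\begin{theorem}\label{thm:example}
There are arbitrarily small smooth data, satisfying (D3) and the hypotheses of Theorem \ref{thm:LT}, for which $B_0\equiv0$ and $B\not\equiv0$.
\end{theorem}

\section{Self-similar profiles and the radiation field}\label{sec:profile}

In this section, we prove parts (a)--(c) of Theorem \ref{thm:scatt}. From now on we fix a dispersive solution. By (D2), we can choose $\kappa$ and $R\geq|M|/\kappa$ so that $T=0$ near $\W$.

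\subsection{Pointwise estimates for the distribution function}

Set
$$F(t,x,v):=f(t,x+t\hat v,v),\qquad K(t,x,v):=\Phi\big(h(t,x+t\hat v),v\big).$$
We have composed $f$ with the flow of the Hamiltonian $\la v\ra$. The Vlasov equation therefore becomes
\begin{equation}\label{vlasov}
\partial_tF+\nabla_vK\cdot\nabla_xF-\nabla_xK\cdot\nabla_vF=0.
\end{equation}

\begin{lemma}\label{lem:F}
We have $|x|\lesssim\la t\ra^\delta$ on the support of $F$, and $|\partial_x^\alpha\partial_v^\beta F|\lesssim\la t\ra^{2\delta|\beta|}\|f_0\|_{C^{N-1}}$ for $|\alpha|+|\beta|\leq N-1$.
\end{lemma}

\begin{proof}
By (D1) and (D2), $|\partial_x^\alpha\partial_v^\beta K|\lesssim\la t\ra^{-1-|\alpha|+\delta}$ on the support of $F$, for $|\alpha|+|\beta|\leq N$. The first claim follows by integrating $\dot x=\nabla_vK$.

Along a characteristic, let $y(t):=\sum\la t\ra^{-2\delta|\beta|}|\partial_x^\alpha\partial_v^\beta F|$, and commute \eqref{vlasov} with $\partial_x^\alpha\partial_v^\beta$. A term in which $\partial_x^{\alpha'}\partial_v^{\beta'}$ falls on $\nabla_vK$, with $(\alpha',\beta')\neq0$, contributes to $\dot y$ at most a multiple of
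$$\la t\ra^{-1-|\alpha'|+\delta-2\delta|\beta'|}\,y\leq\la t\ra^{-1-\delta}\,y.$$
The terms containing $\nabla_xK$ contribute $O(\la t\ra^{-2+3\delta}y)$. The weights decrease in time, so $y$ is bounded by Gr\"onwall's lemma.
\end{proof}

For functions of $(t,x,v)$ or of $(t,v)$, we write $\cO(a)$ if all derivatives of order at most $N-n$ with respect to $t\partial_t$, $\partial_x$, $\partial_v$ are $O(t^{-a+C\delta})$, for $t$ large, $|v|\leq R_0$ and $|x|\lesssim t^\delta$. Then $K\in\cO(1)$ and $\nabla_xK\in\cO(2)$. By Lemma \ref{lem:F} and \eqref{vlasov}, $F\in\cO(0)$.

\subsection{Convergence of the spatial averages}

\begin{proposition}\label{prop:Q}
The average $Q(t,v):=\int F\dd x=\int f\dd x$ satisfies $Q=Q_\infty+\cO(1)$ for some compactly supported $Q_\infty\in C^{N-n}$. For $t\geq1$,
\begin{equation}\label{T3}
|g|T=T_3+\cO(4,0),\qquad T_3:=t^{-3}\big[\la v\ra^4\,\bv\otimes\bv\;Q_\infty\big]_{\hat v=x/t}.
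\end{equation}
As a distribution, $T_3=\int\bv\otimes\bv\,\Lambda_\bv\,Q_\infty\dd v$.
\end{proposition}

\begin{proof}
Write \eqref{vlasov} as $\partial_tF+\nabla_x\cdot(F\nabla_vK)-\nabla_v\cdot(F\nabla_xK)=0$. The slowly decaying term has zero integral in $x$, so
\begin{equation}\label{dQ}
\partial_tQ=\nabla_v\cdot\int F\,\nabla_xK\dd x\in\cO(2).
\end{equation}
This proves the first claim. The Jacobian of $v\mapsto\hat v$ is $\la v\ra^{-5}$. The substitution $y=x-t\hat v$ in \eqref{Gamma} then gives
\begin{equation}\label{Tform}
|g|T(t,x)=t^{-3}\int\big[\la v\ra^5\,\Gamma(h(t,x),v)\,F(t,y,v)\big]_{\hat v=(x-y)/t}\dd y.
\end{equation}
The bracket is supported in $|y|\lesssim t^\delta$, and in a fixed compact subset of $\{|\hat v|<1\}$. Taylor's formula in $y/t$ and $h$ yields \eqref{T3}. The last claim is the change of variables $X=s\bv$.
\end{proof}

\subsection{Asymptotic homogeneity of the metric}

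In $\W$, the gauge condition reads
\begin{equation}\label{z}
z^\nu:=L_\mu\dot h^{\mu\nu}=\bar\partial_\mu h^{\mu\nu}\in\cO(2,0).
\end{equation}
We use it to display the weak null structure \cite{LR10} of $\theta$. Let $\ell^\alpha:=g^{\alpha\mu}L_\mu$.

\begin{lemma}\label{lem:null}
In $\W$, we have
\begin{align}
\theta^{\alpha\beta}={}&\tfrac14\ell^\alpha\ell^\beta P_g(\dot h,\dot h)+(\ell\cdot L)\big(g_{\mu\nu}\dot h^{\alpha\mu}\dot h^{\beta\nu}-\tfrac18g^{\alpha\beta}P_g(\dot h,\dot h)\big)\nonumber\\
&+\mathcal C^{\alpha\beta}(\dot h,\bar\partial h)+\mathcal Q^{\alpha\beta}(\bar\partial h)+\cO(4,1).\label{null2}
\end{align}
Here $\mathcal Q$ is a quadratic form with constant coefficients. The term $\mathcal C$ is a linear combination, with constant coefficients, of $\eta$-contractions of $L\otimes\dot h\otimes\bar\partial h$, the complete contractions being multiplied by $\eta^{\alpha\beta}$. In particular,
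\begin{equation}\label{null1}
\theta=q\,\LL+\cO(3,1),\qquad q:=\tfrac12|\dot h^\TT|^2\in\cO(2,2).
\end{equation}
\end{lemma}

\begin{proof}
Insert $\partial_\mu h=-L_\mu\dot h+\bar\partial_\mu h$ in \eqref{theta}. The terms without $\bar\partial h$ add up to the first line of \eqref{null2}, plus $\frac12g^{\alpha\beta}g_{\mu\nu}z^\mu z^\nu-2\ell^{(\alpha}\dot h^{\beta)\sigma}g_{\sigma\nu}z^\nu$. In view of \eqref{z}, every term outside the first line contains a factor $\bar\partial h$. In such a term, replacing $g$ by $\eta$ produces an error in $\cO(4,1)$. This proves \eqref{null2}.

Since $\ell=L+\cO(1,0)$, we get $\theta=\frac14P_\eta(\dot h,\dot h)\LL+\cO(3,1)$. If $D^{\mu\nu}L_\nu=0$, then $D=c\,\LL+L\odot V+\Pi D\Pi$ with $V\in\omega^\perp$, and $P_\eta(D,D)=2|D^\TT|^2$. Hence $P_\eta(\dot h,\dot h)-2|\dot h^\TT|^2$ is bilinear in $z$ and $\dot h$, with coefficients smooth in $\omega$, and \eqref{null1} follows.
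\end{proof}

\begin{proposition}\label{prop:S}
We have $(S+1)h\in\cO(1,1)$.
\end{proposition}

\begin{proof}
By (D3), the data of $(S+1)h$ are $O(r^{-2})$ and $O(r^{-3})$, with derivatives. Also $-\Box(S+1)h=(S+3)\tau$. By Lemma \ref{lem:wave}, it is enough to prove that $(S+3)\tau\in\cN$.

The class $\cN$ is stable under $S$. It contains the last term of \eqref{red} and, by \eqref{null1}, the difference $\theta-\zeta q\,\LL$. It contains $(S+3)(|g|T)$ by Proposition \ref{prop:Q}. We are left with $(S+3)(\zeta q\,\LL)$. By \eqref{cons} and \eqref{null1}, in $\W$,
$$Lq+\frac2rq=\partial_\alpha(qL^\alpha)=\partial_\alpha J^\alpha,\qquad\text{with }J^\alpha\in\cO(3,1).$$
Since $S=rL+u\partial_t$, it follows that
$$(S+3)q=\partial_t(uq)+\partial_\alpha(rJ^\alpha)-J^\alpha\partial_\alpha r.$$
The right hand side has the form required in $\cN$. This form is preserved under multiplication by $\zeta\,\LL$, whose gradient is in $\cO(1,0)$.
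\end{proof}

\begin{corollary}\label{cor:hinf}
As $\lambda\to\infty$, the functions $h_\lambda(X):=\lambda h(\lambda X)$ converge in $L^1_{\mathrm{loc}}(\{t\geq0\})$ to a function $h_\infty$, homogeneous of degree $-1$. We have $h-h_\infty\in\cO(1,1)$ in $\{|u|\geq1\}$, and
\begin{equation}\label{ext}
\tilde h:=h-\frac{4M}r\,e_0\otimes e_0\in\cO(1,1)\qquad\text{in }\{u\leq0,\ r\geq1\}.
\end{equation}
\end{corollary}

\begin{proof}
We have $\partial_\lambda h_\lambda(X)=((S+1)h)(\lambda X)$. Its $L^1$ norm on a bounded set is $O(\lambda^{-2+C\delta})$, which gives the convergence. For $|u|\geq1$, its $Z$-derivatives are $O(\lambda^{-2+C\delta}\la X\ra^{-1+C\delta}|u|^{-1})$, because each translation produces a factor $\lambda$ and gains a factor $(\lambda|u|)^{-1}$. Integration over $\lambda\geq1$ gives the second claim.

In $\{r>t\geq0\}$, the convergence thus holds in $C^2_{\mathrm{loc}}$. There $\lambda^3\tau(\lambda X)\to0$, because $\tau\in\cO(2,2)$ away from the matter. So $h_\infty$ is a free wave in this region, with data $(4Mr^{-1}e_0\otimes e_0,0)$. By uniqueness it equals $4Mr^{-1}e_0\otimes e_0$, and \eqref{ext} follows.
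\end{proof}

\subsection{The radiation field}

As in \cite{Li17}, we integrate along the approximate outgoing light rays of the Schwarzschild metric. Set
$$u^*:=u-2M\log r,\qquad Y:=rL+2M\partial_t,\qquad S^*:=S+2M\partial_t=Y+u\partial_t.$$
In the coordinates $(u^*,r,\omega)$ we have $Y=r\partial_r$. The field $Y$ commutes with $\partial_t$, $rL$ and $\Omega_{ij}$, and $YS=SY+2M\partial_t$. For a symmetric tensor $D$, let
$$D^\circ:=D-(D^{ij}\omega_i\omega_j)\,\LL.$$
This projection annihilates $\LL$, and does not change $D^{\mu\nu}L_\nu$ or $D^\TT$. Finally, put $H:=rh$ and $\chi:=H^\TT$. By Proposition \ref{prop:S}, both $SH$ and $S^*H$ belong to $\cO(0,1)$ in $\W$.

\begin{lemma}\label{lem:Y}
In $\W$, we have
\begin{gather}
h^{\mu\nu}L_\nu=-\frac{4M}re_0^\mu+\cO(2,-1),\label{hL}\\
YH^\circ\in\cO(1,-1),\qquad u\dot H^\circ\in\cO(0,1)+\cO(1,-1),\qquad SY\chi\in\cO(1,0).\label{YH}
\end{gather}
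\end{lemma}

\begin{proof}
By \eqref{z}, $\partial_t(\tilde h^{\mu\nu}L_\nu)=\bar\partial_\nu\tilde h^{\mu\nu}$. This is in $\cO(2,0)$, and in $\cO(2,1)$ for $u\leq0$ by \eqref{ext}. Lemma \ref{lem:int} gives \eqref{hL}. It follows that $h^{\mu\nu}\partial_\mu\partial_\nu h=4Mr^{-1}\ddot h+\cO(3,1)$. Moreover, $\partial_\mu h^{\alpha\nu}\partial_\nu h^{\beta\mu}\in\cO(3,1)$ by \eqref{z}. Thus \eqref{red} and \eqref{null1} give
$$-\Box h+\frac{4M}r\ddot h=q\,\LL+\cO(3,1).$$
Since $-r\Box h=2L\dot H-L^2H-r^{-2}\Delta_\omega H$, this can be written as
\begin{equation}\label{transport}
2\,\partial_tYH=r^2q\,\LL+E,\qquad E=(rL^2+r^{-1}\Delta_\omega)H+\cO(1,1).
\end{equation}
We have $E\in\cO(1,0)$, and $E\in\cO(1,1)$ for $u\leq0$ by \eqref{ext}. Furthermore,
$$(S+1)E=(rL^2+r^{-1}\Delta_\omega)SH+\cO(1,1)\in\cO(1,1).$$
By \eqref{transport}, $2\partial_tYH^\circ=E^\circ$ and $2\partial_tSY\chi=(S+1)E^\TT$. Both $YH^\circ$ and $SY\chi$ are in $\cO(0,1)$ for $u\leq0$, again by \eqref{ext}. Lemma \ref{lem:int} now gives the first and third claims in \eqref{YH}. The second follows from $u\partial_t=S^*-Y$.
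\end{proof}

We use primes for the derivatives of $\Sigma$ with respect to $s$.

\begin{proposition}\label{prop:rad}
The limit $\Sigma$ exists, is of class $C^2$, and satisfies
\begin{equation}\label{news}
|\Sigma'|+|\nabla_\omega\Sigma'|+\la s\ra|\Sigma''|\lesssim\la s\ra^{-2+C\delta}.
\end{equation}
In $\W'$, with $\Sigma$ and $\Sigma'$ evaluated at $(u^*,\omega)$, we have
\begin{equation}\label{conv}
\la u\ra^{-1}|\chi-\Sigma|+|\dot\chi-\Sigma'|+|S\chi-(u-2M)\Sigma'|\lesssim r^{-1+C\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Follow the integral curve of $Y$ which starts at a point of $\W'$ of radius $r$. At radius $r'\geq r$, the value of $u$ has changed by $2M\log(r'/r)$, so the curve stays in $\W$. We integrate $Y\chi\in\cO(1,-1)$ along it, together with its derivatives by $\partial_t$ and $\Omega_{ij}$. Thus $\chi$ converges to a $C^2$ function of $(u^*,\omega)$. This function is $\Sigma$, because $g^\TT=h^\TT+O(h^2)$. We obtain the first two bounds in \eqref{conv}, as well as
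$$|\nabla_\omega(\dot\chi-\Sigma')|+\la u\ra|\ddot\chi-\Sigma''|\lesssim r^{-1+C\delta}.$$
By \eqref{YH}, $\dot\chi\in\cO(0,2)+\cO(1,0)$. Evaluating at $u^*=s$ and $r\simeq\la s\ra^2$ gives \eqref{news}.

For the last bound, $Yu=2M$ implies
$$Y\big(S\chi-(u-2M)\Sigma'\big)=SY\chi+2M(\dot\chi-\Sigma')=O(r^{-1+C\delta}).$$
The differentiated quantity equals $Y\chi+(u-2M)(\dot\chi-\Sigma')$, so it tends to zero along the curve. We conclude by integrating from infinity.
\end{proof}

\subsection{Identification of the profile and conservation laws}

\begin{proposition}
The function $h_\infty$ of Corollary \ref{cor:hinf} is given by \eqref{hinf}, and \eqref{balance} holds.
\end{proposition}

\begin{proof}
Apply \eqref{green} to $h_\lambda$. By (D3), its data converge in $L^1_{\mathrm{loc}}$ to $(4Mr^{-1}e_0\otimes e_0,0)$. The free wave with data $(r^{-1},0)$ is $r^{-1}-G_{e_0}=r^{-1}\mathbf 1_{\{r>t\}}$. This accounts for the first term of \eqref{hinf}.

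The source contributes $\lambda^{-1}\int\tau(X)\varphi(X/\lambda)\dd X$. After an integration by parts, a term of class $\cN$ contributes $O(\lambda^{-1+C\delta})$. By Proposition \ref{prop:Q}, the matter contributes $16\pi\int\bv\otimes\bv\,\Lambda_\bv(\varphi)Q_\infty\dd v$ in the limit. The remaining term $\zeta q\,\LL$ gives
$$\frac12\int_{\Sp}\LL\int_0^\infty\Big(\int_\R\big(\zeta|\dot\chi|^2\big)\big|_{r=\lambda s}\;\varphi\Big(sL+\frac u\lambda e_0\Big)\dd u\Big)\dd s\dd\omega.$$
By \eqref{news} and \eqref{conv}, the inner integral is bounded, and it converges to $32\pi\mathcal E(\omega)\varphi(sL)$. In total, the source contributes $16\pi\int p\otimes p\,\Lambda_p(\varphi)\dd\m(p)$, and \eqref{hinf} follows from \eqref{LW}.

The gauge condition passes to the limit. Using \eqref{LW} once more, we get
$$0=\partial_\mu h_\infty^{\mu\nu}=4\Big(\int p^\nu\dd\m(p)-Me_0^\nu\Big)G\qquad\text{in }\{t>0\},$$
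which proves \eqref{balance}.
\end{proof}

\section{Modified scattering for the distribution function}\label{sec:scatt}

\subsection{Convergence along the modified characteristics}

Set $\psi_\infty:=\phi_\infty-2M\la v\ra$.

\begin{lemma}\label{lem:K}
There is a vector field $b\in C^{N-n}(\R^3_v)$ such that
$$K=t^{-1}\psi_\infty(v)+\cO(2),\qquad\nabla_xK=t^{-2}b(v)+\cO(3).$$
\end{lemma}

\begin{proof}
Corollary \ref{cor:hinf} and Taylor's formula in $x/t$ give
$$h(t,x+t\hat v)=t^{-1}h_\infty(1,\hat v)+\cO(2),\qquad\nabla h(t,x+t\hat v)=t^{-2}\nabla h_\infty(1,\hat v)+\cO(3).$$
Both expansions follow from \eqref{Phi}, and it remains to compute the coefficient of $t^{-1}$. Since $h_\infty(1,\hat v)=\la v\ra h_\infty(\bv)$, it is equal to
$$-\int\big(2(\bv\cdot p)^2+p\cdot p\big)\,G_p(\bv)\dd\m(p).$$
For null $p$, the integrand is $-2\,\bv\cdot p$. For $p=\bv'$ and $d=d(v,v')$, it is
$$\frac{\cosh2d}{\sinh d}=\frac{e^{-2d}}{\sinh d}+2\cosh d=\frac{e^{-2d}}{\sinh d}-2\,\bv\cdot p.$$
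The coefficient is therefore $\phi_\infty+2\,\bv\cdot\int p\dd\m$, which is $\psi_\infty$ by \eqref{balance}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scatt}]
Only (d) remains. The function in that statement is
$$\tilde F(t,x,v):=F(t,x+\log t\,\nabla\psi_\infty(v),v).$$
It is obtained by composing $F$ with the flow of $t^{-1}\psi_\infty$. Hence it solves \eqref{vlasov} with $K$ replaced by $K(t,x+\log t\,\nabla\psi_\infty,v)-t^{-1}\psi_\infty$, which is in $\cO(2)$. So the support of $\tilde F$ stays bounded. Since $\tilde F\in\cO(0)$, the equation gives $\partial_t\tilde F\in\cO(2)$, and we integrate in time.
\end{proof}

\subsection{The energy-momentum tensor to second order}

Let $\bc(v):=(0,\nabla\phi_\infty(v))$. Functions of $v$ which multiply $T_3$ are evaluated at $\hat v=x/t$.

\begin{proposition}\label{prop:T}
For $t\geq1$, we have $(S+3)(S^*+4)(|g|T)=\partial_\mu(\bc^\mu T_3)+\cO(5,0)$.
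\end{proposition}

\begin{proof}
By \eqref{dQ} and Lemma \ref{lem:K}, $Q=Q_\infty-t^{-1}\nabla_v\cdot(bQ_\infty)+\cO(2)$. In the same way,
$$\partial_t\int x^iF\dd x=\int F\,\partial_{v^i}K\dd x+\nabla_v\cdot\int x^iF\,\nabla_xK\dd x=t^{-1}Q_\infty\partial_{v^i}\psi_\infty+\cO(2).$$
Hence $\int xF\dd x=\log t\;Q_\infty\nabla\psi_\infty+b_1(v)+\cO(1)$ for some $b_1\in C^{N-n}$. Expand \eqref{Tform} to first order in $y/t$ and $h$, and use that $h=h_\infty+\cO(2,0)$ on its support. We find
$$|g|T=T_3-\log t\;\nabla_x\cdot(T_3\nabla\psi_\infty)+T_4+\cO(5,0),$$
where $T_4$ is homogeneous of degree $-4$. The coefficient of $\log t$ is also homogeneous of degree $-4$, and $S\log t=1$. Therefore
$$(S+3)(S^*+4)(|g|T)=\nabla_x\cdot(T_3\nabla\psi_\infty)-2M\partial_tT_3+\cO(5,0).$$
Finally, $\nabla\psi_\infty=\nabla\phi_\infty-2Mx/t$, and $\partial_tT_3+\nabla_x\cdot(T_3\,x/t)=t^{-1}(S+3)T_3=0$.
\end{proof}

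\section{Asymptotics of the radiation field in terms of the scattering state}\label{sec:tail}

In this section, we prove Theorems \ref{thm:tail} and \ref{thm:example}.

\subsection{The memory and the early-time tail}

\begin{proposition}\label{prop:memory}
We have $\Sigma(s,\omega)\to A(\omega)$ as $s\to+\infty$, and $s\,\Sigma(s,\omega)\to B_0(\omega)$ as $s\to-\infty$.
\end{proposition}

\begin{proof}
Let first $u\to+\infty$ with $r=u^2$. By \eqref{conv} and Corollary \ref{cor:hinf},
$$\Sigma(u^*,\omega)=rh_\infty^\TT+o(1)=4\int(p\otimes p)^\TT\,G_p(L+u^{-1}e_0)\dd\m(p)+o(1).$$
The integrand is uniformly bounded. Indeed, for $p=(1,\omega')$ we have $|(p\otimes p)^\TT|\leq2(1-\omega\cdot\omega')$, while $G_p\leq(1-\omega\cdot\omega')^{-1}$. Since $G_p(L+u^{-1}e_0)\to|L\cdot p|^{-1}$, the limit is $A(\omega)$.

Let now $u\to-\infty$ with $r=|u|^3$. By \eqref{conv}, it suffices to find the limit of $u\chi=ur\tilde h^\TT$. The backward Minkowski cone of our point lies in the vacuum region where \eqref{ext} holds. There
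$$-\Box\tilde h=\tau^M+\cO(2,3),$$
where $\tau^M$ is the quadratic part of $\tau$ evaluated on $4Mr^{-1}e_0\otimes e_0$. The contribution of $\tau^M$ to $\tilde h$ is equivariant under rotations, so it has no transverse traceless part. By \eqref{john} and Kirchhoff's formula, the term $\cO(2,3)$ and the remainders in (D3) contribute $O(r^{-1+C\delta}|u|^{-2})$.

What is left is the free wave $k$ with data $(a_0,a_1)$, which is homogeneous of degree $-2$. By scaling, we may compute the limit of $r|u|k$ with $u=-1$ and $t\to\infty$. Kirchhoff's formula gives
$$r\,k(t,x)=\frac r{4\pi t}\int_{|y-x|=t}\Big(a_1+\frac{y-x}t\cdot\nabla a_0+\frac{a_0}t\Big)\dd S\longrightarrow\frac1{4\pi}\int_{y\cdot\omega=1}(a_1-\omega\cdot\nabla a_0)\dd S.$$
To pass to the limit, we used that the integrand is $O(|y|^{-3})$ on the sphere, and that the part of the sphere in $\{|y|\leq\rho\}$ has area $O(\rho^2)$. Since $u=-|u|$, we obtain \eqref{B0}.
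\end{proof}

\subsection{Averages of the pseudotensor across the light cone}

We set $\tilde\theta:=(S^*+4)\theta$. By Proposition \ref{prop:S},
\begin{equation}\label{Sdh}
(S^*+2)\partial h=\partial(S^*+1)h\in\cO(1,2),\qquad(S^*+2)\bar\partial h=\bar\partial(S^*+1)h\in\cO(2,1),
\end{equation}
the second estimate holding in $\W$. It follows from \eqref{theta} that $\tilde\theta\in\cO(2,3)$. The next lemma contains the main cancellation: up to a multiple of $\LL$, the leading part of $\tilde\theta$ is a derivative across the cone.

\begin{lemma}\label{lem:key}
In $\W$, we have both $\tilde\theta^\circ\in\cO(3,2)$ and $\tilde\theta^\circ\in\partial_t\,\cO(3,1)+\cO(4,0)$.
\end{lemma}

\begin{proof}
By \eqref{null2}, $\theta^\circ=\mathcal C^\circ+\mathcal Q^\circ+\cO(3,2)$. The first claim then follows from \eqref{Sdh}.

We turn to the second claim. Write $h=h^\circ+a\,\LL$, so that $a\in\cO(1,0)$ and $L_\mu(\dot h^\circ)^{\mu\nu}=z^\nu$. We denote by $c(\omega)$ any smooth tensor on the sphere. We call a function $k$ \emph{good} if $k\in\cO(0,0)$ and $Yk\in\cO(1,-1)$. By \eqref{YH} and the commutation properties of $Y$, the components of $\dot H^\circ$ and of $r^2\bar\partial h^\circ$ are good. We claim that each component of $r^3\theta^\circ$ has the form
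\begin{equation}\label{struct}
\sum k\,\dot H^\circ_{\mu\nu}+c(\omega)\,r\dot a+\cO(1,0),
\end{equation}
where the sum is finite and the coefficients $k$ are good. To prove this, we examine the terms of \eqref{null2}, modulo multiples of $\LL$ and modulo $\cO(4,0)$. In particular, we discard $\mathcal Q$.

\emph{The first line of \eqref{null2}.} By \eqref{hL}, $\sqrt{|g|}\,\ell=L+4Mr^{-1}e_0+\cO(2,-1)$. Hence this line reduces to terms $r^{-1}c(\omega)P_\eta(\dot h,\dot h)$ and a multiple of $r^{-1}\eta_{\mu\nu}\dot h^{\alpha\mu}\dot h^{\beta\nu}$. Replacing $\dot h$ by $\dot h^\circ$ in these terms produces errors $r^{-1}c(\omega)\dot a\,z\in\cO(4,1)$. What remains belongs to the sum in \eqref{struct}.

\emph{The term $\mathcal C(\dot h^\circ,\bar\partial h^\circ)$.} It belongs to the sum in \eqref{struct}.

\emph{The term $\mathcal C(\dot a\,\LL,\bar\partial h)$.} Each contraction contains three factors $L$. Unless it vanishes or is a multiple of $\LL$, at least two of them are contracted with $\bar\partial h$. So $\bar\partial h$ enters only through
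$$L_\mu L_\nu\bar\partial_\rho h^{\mu\nu}=\bar\partial_\rho(h^{\mu\nu}L_\mu L_\nu)-2h^{\mu\nu}L_\nu\bar\partial_\rho L_\mu\qquad\text{or}\qquad L^\rho L_\nu\bar\partial_\rho h^{\mu\nu}=L(h^{\mu\nu}L_\nu).$$
By \eqref{hL}, both are of the form $r^{-2}c(\omega)+\cO(3,-1)$. As $\dot a\in\cO(1,1)$, we obtain $r^{-2}c(\omega)\dot a+\cO(4,0)$.

\emph{The term $\mathcal C(\dot h^\circ,\bar\partial(a\,\LL))$.} We have $\bar\partial_\rho(aL^\mu L^\nu)=L^\mu L^\nu\bar\partial_\rho a+2r^{-1}a\,L^{(\mu}\Pi^{\nu)}_\rho$. Consider a nonzero contraction which is not a multiple of $\LL$. For the first summand, at least two factors $L$ are contracted, and at most one of them with $\bar\partial a$. For the second summand, at least one factor $L$ is contracted, and $\Pi$ annihilates $L$. In both cases, some factor $L$ is contracted with $\dot h^\circ$. This produces $z$, so the term is in $\cO(4,0)$.

This proves \eqref{struct}. Now $r^3\tilde\theta^\circ=(S^*+1)(r^3\theta^\circ)$, and
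$$(S^*+1)(k\dot H^\circ)=Y(k\dot H^\circ)+\partial_t(k\,u\dot H^\circ),\qquad(S^*+1)(r\dot a)=\partial_tS^*(ra).$$
By \eqref{YH} and $S^*H\in\cO(0,1)$, both expressions belong to $\partial_t\,\cO(0,1)+\cO(1,0)$.
\end{proof}

\begin{proposition}\label{prop:moments}
For $j\in\{0,1\}$, let $m_j(x):=\int u^j\,\zeta\tilde\theta(t,x)\dd t$. There is a continuous function $\beta_\infty$ on $\Sp$ such that, for $r\geq1$,
$$\big|m_0-r^{-2}\beta_\infty(\omega)\,\LL\big|\lesssim r^{-\frac72+C\delta},\qquad|m_1|\lesssim r^{-\frac52+C\delta}.$$
\end{proposition}

\begin{proof}
We may assume that $r$ is large, and we split the integrals at $|u|=r^{1/2}$.

We begin with $m_1$. The region $|u|\geq r^{1/2}$ is acceptable because $\tilde\theta\in\cO(2,3)$. In the region $|u|\leq r^{1/2}$, the error term in \eqref{null1} is acceptable as well. For the main term, $2r^2q=|\dot\chi|^2$ gives
$$2r^2u\,(S^*+4)q=u\,Y|\dot\chi|^2+\partial_t\big(|u\dot\chi|^2\big).$$
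By \eqref{YH}, the first summand is $O(r^{-1+C\delta})$, and so is $|u\dot\chi|^2$ at $|u|=r^{1/2}$. This proves the bound on $m_1$.

Next we estimate $m_0^\circ$. We use the first claim of Lemma \ref{lem:key} for $|u|\geq r^{1/2}$, and the second for $|u|\leq r^{1/2}$. The same argument applies to $\partial_im_0^\circ=\int\bar\partial_i(\zeta\tilde\theta^\circ)\dd t$. We obtain
$$|m_0^\circ|+r|\nabla m_0^\circ|\lesssim r^{-\frac72+C\delta}.$$
Write $m_0=r^{-2}\beta(x)\LL+m_0^\circ$. By \eqref{cons}, $\partial_\alpha\tilde\theta^{\alpha0}=0$ in $\W$, so $\partial_\alpha(\zeta\tilde\theta^{\alpha0})\in\cO(6,0)$. Integrating in $t$, we get
$$r^{-2}\partial_r\beta+\partial_i(m_0^\circ)^{i0}=\partial_im_0^{i0}=O(r^{-5+C\delta}).$$
Thus $|\partial_r\beta|\lesssim r^{-5/2+C\delta}$, and $\beta=\beta_\infty(\omega)+O(r^{-3/2+C\delta})$.
\end{proof}

\subsection{The second scaling limit}

We now consider
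$$w:=(S+1)(S^*+2)h,\qquad w_\lambda(X):=\lambda^2w(\lambda X).$$
By \eqref{red}, $\partial_\alpha w^{\alpha\beta}=0$ and $-\Box w=(S+3)(S^*+4)\tau$.

\begin{definition}
A function $\Xi$ on $\{t\geq0\}$ is \emph{pointlike} if there is a constant $c$ such that
$$\Big|\int_{t>0}\Xi(X)\,\varphi(X/\lambda)\dd X-c\,\varphi(0)\Big|\lesssim\lambda^{-1/3}\|\varphi\|_{C^3}$$
for all $\lambda\geq1$, and all smooth $\varphi$ on $\{t\geq0\}$ supported in $\{t+r\leq10\}$.
\end{definition}

Since $|\varphi(X/\lambda)-\varphi(0)|\lesssim(\la X\ra/\lambda)^{1/3}\|\varphi\|_{C^1}$, a function $\Xi$ is pointlike whenever $\la X\ra^{1/3}\Xi$ is integrable. In particular, this holds for $\Xi\in\cO(5,0)$.

\begin{lemma}\label{lem:point}
The function $(S+3)(S^*+4)(\tau-16\pi|g|T)$ is pointlike.
\end{lemma}

\begin{proof}
We normalize $\|\varphi\|_{C^3}=1$, and start with the last term of \eqref{red}. As $(S^*+2)(h\otimes h)\in\cO(2,1)$, it gives terms $\partial_\mu\partial_\nu\Xi$ with $\Xi\in\cO(2,1)$. Integrate by parts twice. The first boundary term at $t=0$ is the integral of $\varphi(0,x/\lambda)$ against a fixed function of size $\la r\ra^{-4+C\delta}$, so it equals $c\,\varphi(0)+O(\lambda^{-1/3})$. The second boundary term and the bulk term are $O(\lambda^{-1+C\delta})$.

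Next, $(1-\zeta)\tilde\theta\in\cO(5,0)$, so only $(S+3)(\zeta\tilde\theta)$ remains. Let $\varphi_1:=-(S+1)\varphi$. The field $S$ is tangent to $\{t=0\}$, and therefore
$$\int(S+3)(\zeta\tilde\theta)\,\varphi(X/\lambda)\dd X=\int\zeta\tilde\theta\,\varphi_1(X/\lambda)\dd X.$$
We write $X=rL+ue_0$ and expand $\varphi_1$ to first order in $u$. Since $u^2\tilde\theta\in\cO(2,1)$, the right hand side is
$$\int m_0(x)\,\varphi_1(rL/\lambda)\dd x+\lambda^{-1}\int m_1(x)\,\dot\varphi_1(rL/\lambda)\dd x+O(\lambda^{-1+C\delta}).$$
By Proposition \ref{prop:moments}, this equals
$$\lambda\int_{\Sp}\beta_\infty\,\LL\;\Lambda_L(\varphi_1)\dd\omega+c\,\varphi_1(0)+O(\lambda^{-1/3}).$$
It remains to observe that $\Lambda_L(\varphi_1)=-\int_0^\infty\partial_s(s\varphi(sL))\dd s=0$, and that $\varphi_1(0)=-\varphi(0)$.
\end{proof}

\begin{proposition}\label{prop:w}
Let $\mathcal U:=\{1<r<2,\ |u|<1/2\}$. For $\xi\in C_c^\infty(\mathcal U)$ and $\lambda\geq1$, we have
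$$|\la w_\lambda-w_\infty,\xi\ra|\lesssim\lambda^{-1/3}\|\xi\|_{C^3},\qquad w_\infty:=4\int\big(\bv\otimes\bv\;\bc^\mu\partial_\mu G_\bv-\bv\odot\bc\;G\big)Q_\infty\dd v.$$
Moreover, $w_\infty^\TT+B(\omega)G$ is a bounded function near $\{u=0\}$ in $\mathcal U$.
\end{proposition}

\begin{proof}
We apply \eqref{green} to $w_\lambda$. In $\{t\geq0\}$, the function $\varphi$ is supported in $\{t+r\leq10\}$, and $\|\varphi\|_{C^3}\lesssim\|\xi\|_{C^3}$. We normalize $\|\xi\|_{C^3}=1$. At $t=0$,
$$w=(r\partial_r+1)\big((r\partial_r+2)h+2M\dot h\big),\qquad\dot w=(r\partial_r+2)\big((r\partial_r+3)\dot h+2M\ddot h\big).$$
By (D3) and $\ddot h=\Delta h+\tau$, these are $O(\la r\ra^{-3})$ and $O(\la r\ra^{-4+C\delta})$. Hence the data contribute $c\,\varphi(0)+O(\lambda^{-1/3})$.

For the source, we use Lemma \ref{lem:point} and Proposition \ref{prop:T}. The only term which is not pointlike gives $16\pi$ times
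$$\int_{t>1}\partial_i(\bc^iT_3)\,\varphi(X/\lambda)\dd X=-\int_{t>1/\lambda}\bc^iT_3\,\partial_i\varphi\dd X=-\int\bv\otimes\bv\;\Lambda_\bv(\bc^\mu\partial_\mu\varphi)\,Q_\infty\dd v+O(\lambda^{-1}).$$
In view of \eqref{LW}, the stated estimate holds with $w_\infty$ replaced by
$$4\int\bv\otimes\bv\;\bc^\mu\partial_\mu G_\bv\;Q_\infty\dd v+D\,G,$$
for some constant symmetric tensor $D$. This distribution is divergence free in $\mathcal U$, because $w_\lambda$ is. By \eqref{LW}, this means that
$$\Big(4\int\bc^\alpha\bv^\beta Q_\infty\dd v+D^{\alpha\beta}\Big)\partial_\alpha G=0\qquad\text{in }\mathcal U.$$
The most singular part of $\partial_\alpha G$ is $-L_\alpha\boldsymbol\delta'(u)/r$, and the vectors $L$ span $\R^4$. So the bracket vanishes, which identifies the limit with $w_\infty$.

For $v$ in the support of $Q_\infty$, the function $G_\bv$ is smooth on each side of the cone $\{u=0\}$, near the cone and uniformly in $v$. Its jump is $-1/(r\,L\cdot\bv)$. Since $\partial_\mu u=-L_\mu$, the difference
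$$\bc^\mu\partial_\mu G_\bv-\frac{L\cdot\bc}{L\cdot\bv}\,G$$
is bounded near the cone. We have $L\cdot\bc=\omega\cdot\nabla\phi_\infty$ and $L\cdot\bv=\omega\cdot v-\la v\ra$, so the last claim follows from \eqref{B}.
\end{proof}

\subsection{The late-time tail}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
In $\W$, we have $rw^\TT=S(S^*+1)\chi=S\big(Y\chi+\partial_t(u\chi)\big)$. By \eqref{YH},
\begin{equation}\label{wTT}
rw^\TT=\partial_t(u\,S\chi)+\cO(1,0).
\end{equation}
Let $\lambda$ be large, and set $\epsilon:=\lambda^{-1/27}$ and $U:=\epsilon\lambda$. Fix $\omega_0\in\Sp$, $s_-\in[-2,-1]$ and $s_+\in[1,2]$. We use the test function $\xi=r^{-1}\xi_1(u)\xi_2(r)\xi_3(\omega)$, whose factors are non-negative and chosen as follows.
\begin{itemize}
\item $\xi_1$ is the indicator function of $[s_-\epsilon,s_+\epsilon]$, mollified at scale $\epsilon^2$.
\item $\xi_2\in C_c^\infty((1,2))$ is fixed, and has integral one.
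\item $\xi_3$ is a bump function of integral one and width $\epsilon$, centered at $\omega_0$.
\end{itemize}
Then $\|\xi\|_{C^3}\lesssim\epsilon^{-8}$. The projection $D\mapsto D^\TT$ has smooth coefficients in $\mathcal U$, and $B$ is smooth. Proposition \ref{prop:w} therefore gives
\begin{equation}\label{test1}
\int w_\lambda^\TT\,\xi\dd X=-B(\omega_0)+O(\epsilon)+O(\epsilon^{-8}\lambda^{-1/3})=-B(\omega_0)+O(\epsilon).
\end{equation}
On the other hand, by \eqref{wTT},
\begin{equation}\label{test2}
\int w_\lambda^\TT\,\xi\dd X=-\int\xi_1'\,\xi_2\,\xi_3\;(u\,S\chi)(\lambda X)\dd u\dd r\dd\omega+O(\epsilon\lambda^{C\delta}).
\end{equation}
The function $-\xi_1'$ is a unit bump at $s_+\epsilon$ minus a unit bump at $s_-\epsilon$. At the corresponding points $\lambda X$, both $u$ and $u^*$ are equal to $s_\pm U+O(\epsilon U)$. Let $y(s):=s^2\Sigma'(s,\omega_0)$. By \eqref{conv} and \eqref{news}, at these points
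$$u\,S\chi=u(u-2M)\Sigma'(u^*,\omega)+O(\epsilon\lambda^{C\delta})=y(s_\pm U)+O(\epsilon\lambda^{C\delta}).$$
Comparing \eqref{test1} with \eqref{test2}, we conclude that
\begin{equation}\label{osc}
|y(s_+U)-y(s_-U)+B(\omega_0)|\lesssim\epsilon\lambda^{C\delta}\lesssim U^{-1/30},
\end{equation}
uniformly in $s_\pm$ and $\omega_0$, for all large $U$.

Fixing $s_-$ and varying $s_+$, we see that the oscillation of $y$ on $[U,2U]$ is $O(U^{-1/30})$. The same holds on $[-2U,-U]$. Summing over dyadic intervals, we find tensors $B_\pm(\omega_0)$ such that
$$\Sigma'(s,\omega_0)=-\frac{B_\pm(\omega_0)}{s^2}+O\big(|s|^{-2-1/30}\big)\qquad\text{as }s\to\pm\infty.$$
By \eqref{osc}, $B_+-B_-=B$. We integrate in $s$. Proposition \ref{prop:memory} identifies the constants of integration, and shows that $B_-=B_0$.
\end{proof}

\subsection{Solutions with a non-vanishing tail}

\begin{proof}[Proof of Theorem \ref{thm:example}]
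Formulas \eqref{phi} and \eqref{B} define a quadratic map $Q\mapsto B[Q]$. The gradient of the kernel in \eqref{phi} is $O(|v-v'|^{-2})$ on compact sets. So this map is continuous for uniform convergence with supports in a fixed ball.

We first find an even $\bar Q\geq0$ in $C_c^\infty(\R^3)$ with $B[\bar Q]\not\equiv0$. Let $Q_0\geq0$ be a nonzero radial bump function, and let $Q_*(v):=Q_0(v_1,v_2,v_3/2)$. For $|v|,|v'|\lesssim\rho$ with $\rho$ small,
$$-\nabla_v\frac{e^{-2d}}{\sinh d}=\frac{v-v'}{|v-v'|^3}+O\Big(\frac{\rho}{|v-v'|^2}\Big).$$
Symmetrizing in $v$ and $v'$, we find that $\rho\,B[\rho^{-3}Q_*(\cdot/\rho)]\to2I^\TT$ as $\rho\to0$, where
$$I=\int_{\R^3}\frac{y\otimes y}{|y|^3}\,(Q_**Q_*)(y)\dd y=c\int_{\Sp}\frac{\vartheta\otimes\vartheta}{1-\frac34\vartheta_3^2}\dd\vartheta,\qquad c>0.$$
The tensor $I$ is diagonal, with $I_{33}>I_{22}$. Thus $I^\TT\neq0$ for $\omega=(1,0,0)$, and we take $\bar Q=\rho^{-3}Q_*(\cdot/\rho)$ with $\rho$ small and fixed.

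Next we construct the data. Let $\bar f(x,v)$ be the product of $\bar Q(v)$ with a non-negative bump function of $x$ of integral one. Solve
$$-\Delta\Psi=2\pi\varepsilon\int\bar f\,\la v\ra\dd v,\qquad\Psi\to1\text{ at infinity}.$$
Take the metric $\Psi^4\mathrm dx^2$, vanishing second fundamental form, and $f_0:=\varepsilon\Psi^{-5}\bar f(x,\Psi^{-2}v)$. The Hamiltonian constraint is the equation for $\Psi$. The momentum constraint holds because $f_0$ is even in $v$.

As in \cite[Section 1.2]{LT20}, we complete these data by $g_{00}=-1+2M\chi_0(r)/r$ and $g_{0i}=0$, and we determine $\partial_tg_{0\mu}$ from the wave coordinate condition. At $t=0$, the tensor $h^{ij}$ is then pure trace, $\dot h^{ij}=0$, and $\dot h^{0\nu}=-\partial_ih^{i\nu}$. Since $\Psi=1+M/(2r)+O(r^{-2})$ is harmonic for large $r$, condition (D3) holds, and $B_0\equiv0$. The norm in Theorem \ref{thm:LT} is $O(\varepsilon)$.

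For small $\varepsilon$, the constant in (D1) is thus $O(\varepsilon)$, and those in (D2) are uniform. By Lemma \ref{lem:F} and \eqref{dQ}, $|\partial_tQ|\lesssim\varepsilon^2\la t\ra^{-2+C\delta}$, uniformly in $\varepsilon$. Hence $Q_\infty/\varepsilon\to\bar Q$ uniformly as $\varepsilon\to0$. It follows that $B/\varepsilon^2\to B[\bar Q]\not\equiv0$.
\end{proof}

\begin{thebibliography}{CFLN26}

\bibitem[As86]{As86} F. Asakura, \emph{Existence of a global solution to a semi-linear wave equation with slowly decreasing initial data in three space dimensions}, Comm. Partial Differential Equations 11 (1986).

\bibitem[Bi23]{Bi23} L. Bigorgne, \emph{Scattering map for the Vlasov--Maxwell system around source-free electromagnetic fields}, arXiv:2312.12214.

\bibitem[Bi25]{Bi25} L. Bigorgne, \emph{Global existence and modified scattering for the solutions to the Vlasov--Maxwell system with a small distribution function}, Anal. PDE 18 (2025).

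\bibitem[BV24]{BV24} L. Bigorgne and R. Velozo Ruiz, \emph{Late-time asymptotics of small data solutions for the Vlasov--Poisson system}, arXiv:2404.05812.

\bibitem[BVV23]{BVV23} L. Bigorgne, A. Velozo Ruiz and R. Velozo Ruiz, \emph{Modified scattering of small data solutions to the Vlasov--Poisson system with a trapping potential}, arXiv preprint, October 2023.

\bibitem[Bl14]{Bl14} L. Blanchet, \emph{Gravitational radiation from post-Newtonian sources and inspiralling compact binaries}, Living Rev. Relativ. 17 (2014).

\bibitem[BC26]{BC26} G. Boschetti and M. Campiglia, \emph{An asymptotic proof of the classical log soft graviton theorem}, arXiv:2603.09844.

\bibitem[BT87]{BT87} V. B. Braginsky and K. S. Thorne, \emph{Gravitational-wave bursts with memory and experimental prospects}, Nature 327 (1987).

\bibitem[CL23]{CL23} X. Chen and H. Lindblad, \emph{Asymptotics and scattering for wave Klein--Gordon systems}, arXiv:2301.07083.

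\bibitem[CK16]{CK16} S.-H. Choi and S. Kwon, \emph{Modified scattering for the Vlasov--Poisson system}, Nonlinearity 29 (2016).

\bibitem[Ch91]{Ch91} D. Christodoulou, \emph{Nonlinear nature of gravitation and gravitational-wave experiments}, Phys. Rev. Lett. 67 (1991).

\bibitem[CK93]{CK93} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability of the Minkowski space}, Princeton University Press, 1993.

\bibitem[CFLN26]{CFLN26} G. Comp\`ere, D. Fontaine, W.-B. Liu and K. Nguyen, \emph{Gravitational multipoles, antipodal matching relations, and the logarithmic soft graviton theorem}, arXiv:2609.39253.

\bibitem[CGW23]{CGW23} G. Comp\`ere, S. E. Gralla and H. Wei, \emph{An asymptotic framework for gravitational scattering}, arXiv:2303.17124.

\bibitem[FJS21]{FJS21} D. Fajman, J. Joudioux and J. Smulevici, \emph{The stability of the Minkowski space for the Einstein--Vlasov system}, Anal. PDE 14 (2021).

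\bibitem[HV20]{HV20} P. Hintz and A. Vasy, \emph{Stability of Minkowski space and polyhomogeneity of the metric}, Ann. PDE 6 (2020).

\bibitem[IP22]{IP22} A. D. Ionescu and B. Pausader, \emph{The Einstein--Klein--Gordon coupled system: global stability of the Minkowski solution}, Princeton University Press, 2022.

\bibitem[IPWW]{IPWW} A. D. Ionescu, B. Pausader, X. Wang and K. Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov--Poisson system}, Int. Math. Res. Not. (2022).

\bibitem[Jo79]{Jo79} F. John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979).

\bibitem[LS18]{LS18} A. Laddha and A. Sen, \emph{Observational signature of the logarithmic terms in the soft graviton theorem}, arXiv:1806.01872.

\bibitem[LL]{LL} L. D. Landau and E. M. Lifshitz, \emph{The classical theory of fields}, 4th ed., Pergamon, 1975.

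\bibitem[Li17]{Li17} H. Lindblad, \emph{On the asymptotic behavior of solutions to Einstein's vacuum equations in wave coordinates}, Comm. Math. Phys. 353 (2017); arXiv:1606.01591.

\bibitem[LR10]{LR10} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).

\bibitem[LT20]{LT20} H. Lindblad and M. Taylor, \emph{Global stability of Minkowski space for the Einstein--Vlasov system in the harmonic gauge}, Arch. Ration. Mech. Anal. 235 (2020), 517--633; arXiv:1707.06079.

\bibitem[LO24]{LO24} J. Luk and S.-J. Oh, \emph{Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions}, arXiv preprint, 2024.

\bibitem[LOY25]{LOY25} J. Luk, S.-J. Oh and D. Yu, \emph{Late-time tail for a scalar quasilinear wave equation satisfying the weak null condition}, arXiv:2510.22122.

\bibitem[MWZ26]{MWZ26} Y. Ma, X. Wu and W. Zhang, \emph{Gravitational radiation coupled to a real massive scalar field}, arXiv:2610.33928.

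\bibitem[MTT12]{MTT12} J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Price's law on nonstationary space-times}, Adv. Math. 230 (2012).

\bibitem[RR92]{RR92} G. Rein and A. D. Rendall, \emph{Global existence of solutions of the spherically symmetric Vlasov--Einstein system with small initial data}, Comm. Math. Phys. 150 (1992).

\bibitem[SSS20]{SSS20} A. P. Saha, B. Sahoo and A. Sen, \emph{Proof of the classical soft graviton theorem in $D=4$}, JHEP 06 (2020) 153.

\bibitem[SS19]{SS19} B. Sahoo and A. Sen, \emph{Classical and quantum results on logarithmic terms in the soft theorem in four dimensions}, JHEP 02 (2019) 086.

\bibitem[SS22]{SS22} B. Sahoo and A. Sen, \emph{Classical soft graviton theorem rewritten}, JHEP 01 (2022) 077; arXiv:2105.08739.

\bibitem[ST25]{ST25} V. Schlue and M. Taylor, \emph{Inverse modified scattering and polyhomogeneous expansions for the Vlasov--Poisson system}, Nonlinearity 38 (2025).

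\bibitem[Th92]{Th92} K. S. Thorne, \emph{Gravitational-wave bursts with memory: the Christodoulou effect}, Phys. Rev. D 45 (1992).

\bibitem[Wa22]{Wa22} X. Wang, \emph{Global stability of the Minkowski spacetime for the Einstein--Vlasov system}, arXiv:2210.00512.

\end{thebibliography}

\end{document}
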